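\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ba}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\bp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tld}{\widetilde}
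\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Centers of log canonicity and pure subrings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We call a complex scheme \emph{lc-pure} if its coordinate rings are locally pure subrings of those of semi-log canonical pairs. Like $F$-purity, this condition needs no normality or $\bQ$-Cartier hypothesis and passes to pure subrings. We prove that every union of log canonical centers of a log canonical pair is lc-pure. We then show that lc-purity is equivalent to semi-log canonicity for demi-normal $\bQ$-Gorenstein schemes and, using the recent theorem on good minimal models, to being of log canonical type for normal varieties. This proves a conjecture of Schwede in a strong form, and answers a question of Zhuang: pure subrings of singularities of log canonical type are of log canonical type.
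\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a characteristic zero counterpart of $F$-purity, and the singularities of unions of log canonical centers.

Schwede proved that a finite union of centers of $F$-purity of a sharply $F$-pure triple is $F$-pure \cite[Theorem 7.1]{Sch10}. He deduced that if a complex pair $(X,\Delta)$ has dense sharply $F$-pure type, then every union $W$ of its log canonical centers has dense $F$-pure type \cite[Corollary 7.3]{Sch10}. It is not known whether all log canonical pairs satisfy this arithmetic hypothesis. He therefore asked for an extension of log canonicity to schemes that are neither normal nor $\bQ$-Gorenstein, together with a characteristic zero proof of the conjecture that $W$ belongs to the extended class whenever $(X,\Delta)$ is log canonical \cite[Question 8.2]{Sch10}.

A good deal is known about $W$ for log canonical pairs. It is seminormal and quasi-log canonical \cite{Amb03, Fuj11}, and it is Du Bois \cite{KK10}. The normalization of each center satisfies subadjunction \cite{Kaw98, FH23}, and is of log canonical type by the b-semiampleness theorem \cite{BFMT25}. None of these conclusions is known to match $F$-purity. The last one forgets how $W$ is glued, and normal $\bQ$-Gorenstein Du Bois singularities need not be log canonical. Ambro's quasi-log structure can be read as one answer to Schwede's question. However, $F$-purity has two further features which, to our knowledge, have not been established for that class: it descends to pure subrings, and a normal $F$-pure ring carries a log canonical boundary \cite{SS10}.

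We take the first feature as a definition. A scheme is \emph{lc-pure} if it is locally the spectrum of a pure subring of a ring $S$ such that $(\Spec S,\Delta)$ is semi-log canonical for some $\Delta$. This is the smallest local class that contains the underlying schemes of semi-log canonical pairs and descends to pure subrings. Hence the following theorem proves the conjecture for every class with those properties.

\vskip 6pt\noindent
{\bf Theorem \ref{TheoremUnion}. }{\it Suppose that $(X,\Delta)$ is log canonical. Then every union $W$ of log canonical centers is lc-pure. In fact, $\O_W$ is locally a direct summand of the coordinate ring of a semi-log canonical pair.}
\vskip 6pt

This follows fairly quickly from known results. The main work is to show that lc-purity really extends log canonicity, so that it admits nothing new where the classical notions make sense.

\vskip 6pt\noindent
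{\bf Corollary \ref{CorollaryQGorenstein}. }{\it Suppose that $X$ is lc-pure, with normalization $X^\nu$ and conductor divisor $C$. If $K_{X^\nu}+C$ is $\bQ$-Cartier, then $(X^\nu,C)$ is log canonical. In particular, a demi-normal $\bQ$-Gorenstein scheme is lc-pure if and only if it is semi-log canonical.}

\vskip 6pt\noindent
{\bf Theorem \ref{TheoremLCType}. }{\it A normal affine variety $X$ is lc-pure if and only if there is an effective $\bQ$-divisor $\Delta_X$ such that $(X,\Delta_X)$ is log canonical.}
\vskip 6pt

In particular, pure subrings and reductive quotients of singularities of log canonical type are of log canonical type (Corollary \ref{CorollaryZhuang}). This was asked by Zhuang \cite{Zhu24}, who proved the Kawamata log terminal analogue; see also \cite[Question 8.5]{BGLM24}. Godfrey and Murayama settled the case in which $K_X$ is Cartier \cite[Corollary B]{GM22}, and Takagi and Yamaguchi obtained a further partial answer \cite[Theorem 1.4]{TY23}. As far as we know, even the $\bQ$-Gorenstein case was open in general.

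Theorem \ref{TheoremLCType} uses the existence of good minimal models, which is proved in the recent preprints \cite{Ope26, HJL26}. We state what we need as Theorem \ref{TheoremFiniteGeneration}. Theorem \ref{TheoremUnion} and Corollary \ref{CorollaryQGorenstein} do not depend on it.

Here is the method. Given a pure morphism $Y\to X$, we view a splitting as a rank one quotient of a Hodge bundle. That quotient is nef, and it plays the part of the moduli divisor in \cite{Kaw98}. The result is a canonical bundle formula for pure morphisms, of the kind suggested in \cite{Zhu24}. For finite covers, a related use of splittings appears in \cite{McD23}. To turn the nef divisor into a boundary we pass to $Y\times_X Y$, in the spirit of Viehweg's fiber product trick \cite{Vie83}. If $K_Y+\Delta\sim_\bQ 0$, the log canonical divisor of this product is formally the pullback of $-K_X$. Finite generation of a log canonical ring supplies sections of its multiples, and purity carries them down to $X$.

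Two things are not proved here. We do not show that $W$ has dense $F$-pure type. We also do not construct a semi-log canonical boundary on a demi-normal lc-pure scheme that is neither normal nor $\bQ$-Gorenstein. See Section \ref{SectionQuestions}.

\section{Definitions and notations}

Apart from localizations, all schemes are reduced and of finite type over $\bC$. Boundaries have rational coefficients. We follow \cite{KM98, Kol13} for log canonical (lc), divisorially log terminal (dlt) and semi-log canonical (slc) pairs, and we write snc for simple normal crossings. A scheme is \emph{demi-normal} if it is $\mathrm{S}_2$ and its singular codimension one points are nodes. A normal variety is of \emph{lc type} if it locally underlies an lc pair. The \emph{conductor divisor} of $X$ is the sum of the prime divisors of $X^\nu$ that lie over the non-normal locus of $X$.

\subsection{Pure subrings}

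A ring map $R\to S$ is \emph{pure} if it remains injective after tensoring with any $R$-module. Equivalently, for every finitely generated $R$-submodule $S_0\subseteq S$ containing $1$, there is an $R$-linear map $\lambda:S_0\to R$ with $\lambda(1)=1$; see \cite[Corollary 5.3]{HR76}. We call $\lambda$ a \emph{splitting on $S_0$}.

\begin{definition}
A scheme is \emph{lc-pure} if it is covered by affine open sets $\Spec R$, each admitting a pure map $R\to S$ such that $(\Spec S,\Delta)$ is slc for some $\Delta$.
\end{definition}

\begin{lemma}
\label{LemmaBasic}
If $\Spec R$ is lc-pure, then there is a pure map $R\to S$ with $(\Spec S,\Delta)$ slc. Moreover $\Spec R$ is Du Bois, and $\Spec R_1$ is lc-pure for every pure subring $R_1\subseteq R$.
\end{lemma}
\begin{proof}
Take a finite cover by sets $\Spec R_i$ with pure maps $R_i\to S_i$ as in the definition. The map $R\to\prod R_i$ is faithfully flat, so $R\to\prod S_i$ is pure, and so is $R_1\to\prod S_i$. Finally, slc singularities are Du Bois \cite[Corollary 6.32]{Kol13}, and so are their pure subrings \cite{GM22}.
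\end{proof}

\subsection{Valuations and forms}

By a \emph{valuation} of a function field $L$ we mean a nonnegative rational multiple of $\ord_F$, where $F$ is a prime divisor on a normal model of $L$. We identify $F$ with $\ord_F$. The trivial valuation is allowed, so that the class is closed under restriction to subfields. For a nonzero rational $b$-canonical form $\theta$ of $L$, set
\[
A_\theta(c\cdot\ord_F)=c\left(1+\tfrac1b\ord_F\theta\right).
\]
If $\theta$ trivializes $b(K_Y+\Delta)$, this is the log discrepancy with respect to $(Y,\Delta)$. By the ramification formula it is unchanged under finite extensions of $L$. For a valuation $u$ of any larger field, we write $A_\theta(u)$ for $A_\theta(u|_L)$.

\begin{lemma}
\label{LemmaProduct}
Suppose that $L_1$ and $L_2$ are function fields containing a function field $K$. Let $s_i$ be a $b$-canonical form of $L_i$ and let $\omega$ be a canonical form of $K$. On a component of $\Spec(L_1\otimes_K L_2)$, consider the $b$-canonical form $\Theta=s_1s_2/\omega^b$. Then for every valuation $u$,
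\[
A_\Theta(u)\ge A_{s_1}(u)+A_{s_2}(u)-A_\omega(u).
\]
\end{lemma}
\begin{proof}
A nonzero top form $d\log z_1\wedge\dots\wedge d\log z_n$ has $A\ge0$ at every valuation. It has $A=0$ at the trivial valuation. It also has $A=0$ if one $z_i$ has nonzero value and the others are units whose residues form a transcendence basis of the residue field. Choose a form $\omega_0$ of this kind for $u|_K$, and complete it to a form $\omega_0\wedge\eta_i$ of this kind for $u|_{L_i}$. Multiplying $\omega$ or $s_i$ by a function changes both sides of the inequality equally. So we may assume that $\omega=\omega_0$ and $s_i=(\omega_0\wedge\eta_i)^b$. Then the right side is zero and $\Theta=\pm(\omega_0\wedge\eta_1\wedge\eta_2)^b$.
\end{proof}

\subsection{Embedded models}

We will need to resolve reducible schemes while remembering their nodes. The construction below is essentially the one used in the proof of \cite[Theorem 1.2]{Fuj14}.

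\begin{lemma}
\label{LemmaModel}
Suppose that $Z$ is an equidimensional proper closed subscheme of a smooth quasi-projective variety $\cB$. Mark finitely many codimension one points of $Z$, each a node joining two distinct components. Let $\theta$ be a rational section of $\omega_Z^{b}$ that is a generator at the generic points and the marked nodes. Let $N$ be a $\bQ$-divisor on $\cB$ whose support contains none of these points. Then there are a projective morphism $\rho:\cA\to\cB$ from a smooth scheme, a $\bQ$-divisor $\Gamma_0$ on $\cA$, and a reduced divisor $T$ such that:
\begin{itemize}
\item[(a)] $\Supp\Gamma_0\cup\Supp\rho^*N$ is snc, and the components of $T$ have coefficient $1$ in $\Gamma_0$.
\item[(b)] $T\to Z$ is birational and is an isomorphism over the marked nodes, which are the only singular codimension one points of $T$.
\item[(c)] $b(K_\cA+\Gamma_0)$ is trivialized by a form whose residue along $T$ is $\theta$.
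\end{itemize}
\end{lemma}
\begin{proof}
At the chosen points $Z$ has at worst hypersurface singularities. So a general complete intersection $\cA_0\supseteq Z$ of dimension $\dim Z+1$ and of high degree is smooth at these points. Discard the components of $\cA_0$ that contain no component of $Z$. Over the semi-local ring of $\cA_0$ at the chosen points, lift $\theta$ to a generator $\Xi$ of $\omega_{\cA_0}^b(bZ)$. Take a log resolution $\cA\to\cA_0$ that is an isomorphism over those points \cite[Theorem 10.45]{Kol13}. Let $T$ be the strict transform of $Z$ and put $\Gamma_0=-\frac1b\Div\Xi$. Finally, blow up the unmarked components of the singular locus of $T$, one at a time.
\end{proof}

\section{Unions of centers of log canonicity}

In this section we realize a union of lc centers as the vertex of an slc cone. The first half of the proof is the standard argument of Ambro and Fujino; compare with \cite[Theorem 9.1]{Fuj11} and \cite{KK10}.

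\begin{theorem}
\label{TheoremUnion}
Suppose that $(X,\Delta)$ is log canonical. Then every union $W$ of log canonical centers is lc-pure. In fact, $\O_W$ is locally a direct summand of the coordinate ring of a semi-log canonical pair.
\end{theorem}
\begin{proof}
We may assume that $X$ is affine, that $K_X+\Delta\sim_\bQ0$, and that $W\ne X$. Start from a log resolution on which the preimage of $W$ is part of the snc divisor, and construct from it a $\bQ$-factorial dlt model $\pi:(X',\Delta')\to X$; see \cite[Theorem 10.4]{Fuj11}. The two models agree at the generic point of each lc center of $(X',\Delta')$. Let $T$ be the sum of the components of $\lfloor\Delta'\rfloor$ that map into $W$. Then every lc center of $(X',\Delta')$ that maps into $W$ lies in $T$. In particular $\pi(T)=W$.

We claim that $H^0(T,\O_T)=H^0(W,\O_W)$. Choose a log resolution $\tld X\to X'$ that is an isomorphism over the generic points of the lc centers. Let $\mu:\tld X\to X$ be the composition, $\tld\Delta$ the crepant pullback of $\Delta$, and $\tld T$ the strict transform of $T$. The divisor $E=\lceil-\tld\Delta^{<1}\rceil$ is effective and $\mu$-exceptional, and
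\[
E-\tld T\sim_\bQ K_{\tld X}+\{\tld\Delta\}+\tld\Delta^{=1}-\tld T.
\]
By \cite[Theorem 6.3]{Fuj11}, the support of a nonzero local section of $R^1\mu_*\O(E-\tld T)$ contains the image of a stratum of $(\tld X,\tld\Delta^{=1}-\tld T)$. No such image lies in $W$. Hence $\O_X=\mu_*\O(E)\to\mu_*\O_{\tld T}(E)$ is surjective. The target contains $\pi_*\O_T$, and the claim follows.

The divisor $T$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}. By adjunction it carries an slc boundary $\Delta_T$ with $K_T+\Delta_T\sim_\bQ0$. The same holds for $T_1=T\times\bP^1$, if we add $T\times\{0,\infty\}$ to the boundary. Fix an ample line bundle $L$ on $T_1$ and put
\[
S=\bigoplus_{i\ge0}H^0(T_1,L^i),\qquad Y=\Spec S.
\]
The degree zero part of $S$ is $H^0(W,\O_W)$, which is therefore a direct summand.

It remains to see that $Y$ underlies an slc pair. The vertex $W\subseteq Y$ has codimension at least two, and its complement $Y^\circ$ is a $\mathbb{G}_m$-bundle over $T_1$. Since $T_1$ is covered by complete curves, $H^0(T_1,L^i)=0$ for $i<0$, and so $S=H^0(Y^\circ,\O)$. Thus $Y$ is demi-normal. Let $\Delta_Y$ be the cone over the boundary of $T_1$. A pluricanonical form trivializing the log canonical divisor of $T_1$, multiplied by a power of the invariant form on the fibers, trivializes a multiple of $K_Y+\Delta_Y$. On the total space of $L^{-1}$ this form has a logarithmic pole along the zero section. That total space is proper and birational over $Y$, so $(Y,\Delta_Y)$ is slc, as in \cite[Lemma 3.1]{Kol13}.
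\end{proof}

\begin{example}
Two coordinate planes of $\bA^4$ that meet only at the origin form a union of lc centers of the toric pair, and this union is not $\mathrm{S}_2$. Its coordinate ring is the ring of torus invariants $\bC[ua,ub,vc,vd]\subseteq\bC[u,v,a,b,c,d]/(uv)$.
\end{example}

\section{Relations to Hodge bundles and the conductor}

In this section we prove a canonical bundle formula for lc-pure schemes. We first fix some notation, which is also used in Section \ref{SectionBoundaries}.

\begin{setting}
\label{Setting}
Suppose that $X=\Spec R$ is lc-pure. Let $X_0$ be a component of positive dimension, $K$ its function field, and $\omega$ a nonzero canonical form of $K$. Choose a pure map $R\to S$ and an slc pair $(Y=\Spec S,\Delta)$ such that:
\begin{itemize}
\item[(i)] $Y$ is equidimensional and each node of $Y$ joins two distinct components.
\item[(ii)] For some $b>0$, the divisor $b(K_Y+\Delta)$ is trivialized by a $b$-canonical form $s$.
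\item[(iii)] $A_s(w)\ge0$ for every valuation $w$ of a component of $Y$ that is nonnegative on $R$.
\end{itemize}
We write $S_K=S\otimes_RK$ and $Y_K=\Spec S_K$.
\end{setting}

Such a choice is possible. For (i) and (ii), pass to the disjoint union of an affine cover, multiply the pieces by affine spaces, and take the double cover of \cite[5.23]{Kol13}. Each of these operations is pure. For (iii), embed $Y$ in $X\times\bA^r$ and let $h$ be a general polynomial of degree $k\gg0$. Replace $s$ by $s/h^b$ and $\Delta$ by $\Delta+\Div h$. On a log resolution of the closure of $Y$ in $X\times\bP^r$, this adds a general member of a free linear system to the crepant boundary and subtracts $k$ times the hyperplane at infinity. All coefficients are then at most $1$.

Let $\bp$ be a codimension one point of $X_0$. A \emph{vertical divisor over $\bp$} is a prime divisor of $Y^\nu$ that lies on a component dominating $X_0$ and whose generic point maps to $\bp$. Put
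\[
F_\bp=\{x\in S_K : w(x)+A_s(w)>0\text{ for all vertical divisors $w$ over $\bp$}\}.
\]
This is a module over the normalization of $\O_{X_0,\bp}$.

\begin{lemma}
\label{LemmaExtension}
Extension by zero to the components of $Y$ that do not dominate $X_0$ embeds $F_\bp$ in $S_\bp$.
\end{lemma}
\begin{proof}
Since $Y$ is $\mathrm{S}_2$, it suffices to check regularity at the codimension one points over $\bp$. A vertical divisor has $A_s(w)\le1$, so $w(x)\ge0$. If $w$ is a branch of a node, then $A_s(w)=0$, so $w(x)>0$. Thus the extended function vanishes at the node on both branches, and is regular there.
\end{proof}

\begin{proposition}
\label{PropHodge}
In Setting \ref{Setting}, there is a finite dimensional $K$-subspace $V\subseteq S_K$ containing $1$, with the following property. There are a finite Galois extension $K'/K$ with group $G$, a smooth $G$-variety $X'$ projective over $X_0$ with function field $K'$, a reduced snc divisor $\Sigma$ on $X'$, and a $G$-stable locally free sheaf $\cV\subseteq V\otimes_KK'$ of full rank, such that:
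\begin{itemize}
\item[(a)] $\cV$ is nef over $X_0$.
\item[(b)] $\O_{X'}(-\Lambda)\cdot1\subseteq\cV$, where $\Lambda=\Div_{X'}(\omega)+\Sigma$.
\item[(c)] Let $w$ be a valuation of a component of $Y_{K'}$ that is nonnegative on $R$ and nontrivial on $K$. If $x$ lies in the stalk of $\cV$ at the center of $w$, then $w(x)+A_s(w)\ge A_\omega(w)$.
\end{itemize}
\end{proposition}

Since $(X',\Sigma)$ is lc, we also have
\begin{equation}
\label{EquationLambda}
v(\Lambda)\le A_\omega(v)\quad\text{for every valuation $v$ centered on $X'$.}
\end{equation}

\begin{proof}
\emph{Step 1: the space $V$.} Choose an affine open set $Y^\circ\subseteq Y$ that contains the generic points and nodes of $Y_K$, is snc, misses $\Delta$ and the other components of $Y$, and maps into a smooth open set $U\subseteq X_0$. Extracting a $b$th root $\sigma$ of $s$ gives an \'etale $\mu_b$-torsor $Y^\sharp\to Y^\circ$. Apply Lemma \ref{LemmaModel} to the closure of $Y^\sharp$ in some $\bP^r\times U$, with $\theta=\sigma$, with $N=0$, and with the nodes of $Y^\sharp_K$ marked.

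The resulting divisor $\Gamma_0$ is integral. By (iii), its components that meet $T$ have coefficient at most $1$. Put $E=(\Gamma_0^{=1}-T)|_T$. Shrink $U$ so that $\omega$ generates $\omega_U$ and $(\cA,\Supp\Gamma_0)$ is log smooth over $U$, and let $f:T\to U$ be the projection. We identify a section $y\,\sigma/\omega$ of $f_*\omega_{T/U}(E)$ with the rational function $y$. Thus $1$ is a section over $U$.

On each component of $T$, the lc places of $E$ plus the double locus are exactly the valuations with $A_s=0$. Hence the generic fiber $H$ of $f_*\omega_{T/U}(E)$ has the following description. It consists of the rational functions $y$ on $Y^\sharp_K$ that are regular at the nodes and satisfy $w(y)+A_s(w)\ge0$ for all $w$ trivial on $K$, with strict inequality whenever $A_s(w)>0$. In particular $\mu_b$ acts on $H$. Put $V=H^{\mu_b}$. Elements of $V$ are regular at all codimension one points of the $\mathrm{S}_2$ scheme $Y_K$, so $1\in V\subseteq S_K$.

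\emph{Step 2: the extension.} Let $\mathbb{L}$ be the local system $R^{\delta}(f|_{T\setminus E})_!\bZ$ modulo torsion, where $\delta$ is the relative dimension. Fix a projective compactification of $X_0$. Call a smooth projective alteration $\overline{X}{}'$ of it, with an snc divisor $\Sigma$, \emph{admissible} if $U'=\overline{X}{}'\setminus\Sigma$ is finite \'etale over an open subset of $U$ and $\mathbb{L}/3\mathbb{L}$ is constant on $U'$. The local monodromies around $\Sigma$ are then unipotent.

Pull $(\cA,\Gamma_0)$ back to $U'$, and compactify over $\overline{X}{}'$ so that the closure of $\Gamma_0$ and the preimage of $\Sigma$ form an snc divisor. We obtain a projective morphism $f':(T',E')\to\overline{X}{}'$ from an snc pair, all of whose strata are dominant and are smooth over $U'$. In this situation \cite[Theorem 7.1]{FF14} says that
\[
\cH=f'_*\omega_{T'/\overline{X}{}'}(E')
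\]
is locally free and nef, and that it is dual to $\mathrm{Gr}_F^0$ of the canonical extension of the variation of mixed Hodge structure on $\mathbb{L}$. By the last assertion and unipotence, $\cH$ commutes with pullback between admissible models.

Let $v$ be a prime divisor of $\overline{X}{}'$ with uniformizer $t$, and let $K'$ be the function field. We claim that
\begin{equation}
\label{EquationLattice}
\cH_v=\{y\in H\otimes_KK' : w(y)+A_s(w)>A_\omega(w)-w(t)\text{ for all $w$ extending $v$}\}.
\end{equation}
Write $\omega=c\,\omega_0$, where $\omega_0$ is a generator at $v$. Then $A_\omega(w)=w(c)+w(t)$, so the condition says that $A_{y\sigma/c}(w)>0$. This holds if $y\sigma/c$ is a section of $\omega_{T'}(E')$, because no stratum is vertical. Conversely, it forces $y\sigma/c$ to be regular along the divisors of $T'$ over $v$. This proves the claim.

Now fix an admissible model that is equivariant for a Galois extension $K'/K$, and let $X'$ be the preimage of $X_0$. By \eqref{EquationLattice}, the sheaf $\cH$ is stable under both $G$ and $\mu_b$. Put $\cV=\cH^{\mu_b}|_{X'}$. It is a direct summand of $\cH|_{X'}$, which gives (a).

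\emph{Step 3: the two inequalities.} Statement (b) holds on $U'$. Along a component of $\Sigma$, a local equation $\varphi$ of $\Lambda$ satisfies $w(\varphi)=A_\omega(w)$. So $\varphi$ is a section of $\cV$ there, by (iii) and \eqref{EquationLattice}.

For (c), let $t$ be a uniformizer for $w|_{K'}$ and let $e\ge1$. Choose an admissible model over $\overline{X}{}'$, with function field $K'(t^{1/e})$, on which the extension of $w|_{K'}$ is centered at a divisor. Since $\cH$ commutes with pullback, \eqref{EquationLattice} gives $w(x)+A_s(w)>A_\omega(w)-w(t)/e$. Now let $e\to\infty$.
\end{proof}

We can now prove the canonical bundle formula. It says that $X^\nu$ underlies a generalized lc pair, in the sense of \cite{BZ16}, whose boundary contains the conductor.

\begin{theorem}
\label{TheoremCBF}
Suppose that $X$ is affine and lc-pure, with conductor divisor $C$. Then there are a projective birational morphism $\mu:X^\flat\to X^\nu$ from a normal scheme, a $\mu$-nef $\bQ$-Cartier $\bQ$-divisor $M$, and a $\bQ$-divisor $B$ such that
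\[
K_{X^\flat}+B+M=0,\qquad (X^\flat,B)\text{ is sub-lc},\qquad \mu_*B\ge C.
\]
\end{theorem}
\begin{proof}
We work with one component $X_0$, in the notation of Proposition \ref{PropHodge}. Choose elements $e_i\in S$ whose images form a basis of $V$. There is a dense open set $U_0\subseteq X_0$, inside the smooth locus of $X$, over which $\omega$ is a generator and the $e_i$ form a basis of $\cV$.

Let $\bp$ be one of the finitely many codimension one points of $X_0$ outside $U_0$. Let $O$ be the normalization of $\O_{X_0,\bp}$, and let $t$ generate its Jacobson radical. Write $\omega=c\,\omega_0$, where $\omega_0$ is a generator on $\Spec O$. Let $O'$ be the integral closure of $O$ in $K'$, and let $\cV'$ be the pullback of $\cV$ to $\Spec O'$. By Proposition \ref{PropHodge}(c),
\[
w(x)+A_s(w)\ge w(t)
\]
for all $x\in c^{-1}\cV'$ and all extensions $w$ of vertical divisors over $\bp$. Take an $O$-basis $a_j$ of $O'$, with dual basis $a_j^*$ for the trace. Ramification is tame, so $w(a_j^*)>-w(t)$. Since $\cV'$ is $G$-stable, it follows that $\Tr(a_j^*x)\in F_\bp$. But $x=\sum_j\Tr(a_j^*x)\otimes a_j$. Hence
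\[
c^{-1}\cV'\subseteq F'_\bp\otimes_OO'
\]
for some finitely generated $O$-submodule $F'_\bp\subseteq F_\bp\cap V$.

By Lemma \ref{LemmaExtension}, there is a finitely generated $R$-module $S_0\subseteq S$ containing $1$ and the $e_i$, with $F'_\bp\subseteq(S_0)_\bp$ for each of these $\bp$. Let $\lambda$ be a splitting on $S_0$. It induces a $K$-linear map $\lambda:V\to K$ with $\lambda(F'_\bp)\subseteq O$.

If $X$ is not normal at $\bp$, we claim that $\lambda(F'_\bp)\subseteq tO$. Otherwise $F'_\bp\to R_\bp$ is surjective, so $R_\bp$ is a direct summand of $F'_\bp$. Then $R_\bp$ is a subring of $K$. By $K$-linearity, $R_\bp=\lambda(F'_\bp)$ is an $O$-module. Thus $R_\bp=O$, a contradiction.

Let $X''$ be the normalized blow-up of the $G$-stable fractional ideal $\lambda(\cV)$ of $X'$, and write $\lambda(\cV)\O_{X''}=\O_{X''}(M'')$. This line bundle is a quotient of the pullback of $\cV$, so it is nef over $X_0$. The invariant divisor $M''$ is the pullback of a $\bQ$-Cartier $\bQ$-divisor $M$ on $X^\flat=X''/G$. Put $K_{X^\flat}=\Div\omega$ and $B=-K_{X^\flat}-M$.

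Since $\lambda(1)=1$, Proposition \ref{PropHodge}(b) gives $v(M'')\ge-v(\Lambda)$ for all $v$ centered on $X''$. So the log discrepancy $A_\omega(v)+v(M)$ of $(X^\flat,B)$ is nonnegative, by \eqref{EquationLambda}. The coefficient of $B$ along a prime divisor $v$ of $X_0^\nu$ is $v(\lambda(\cV))-\ord_v\omega$. Over $U_0$ it is nonnegative because $\lambda(e_i)\in R$. Over $\bp$ it is nonnegative because $\lambda(\cV')\subseteq cO'$. At non-normal points it is at least $1$, because there $\lambda(\cV')\subseteq ctO'$.
\end{proof}

\begin{corollary}
\label{CorollaryQGorenstein}
Suppose that $X$ is lc-pure, with normalization $X^\nu$ and conductor divisor $C$. If $K_{X^\nu}+C$ is $\bQ$-Cartier, then $(X^\nu,C)$ is log canonical. In particular, a demi-normal $\bQ$-Gorenstein scheme is lc-pure if and only if it is semi-log canonical.
\end{corollary}
\begin{proof}
We may assume that $X$ is affine. Write $K_{X^\flat}+C^\flat=\mu^*(K_{X^\nu}+C)$. Then $C^\flat-B$ is $\mu$-nef and $\mu_*(B-C^\flat)\ge0$. The negativity lemma \cite[Lemma 3.39]{KM98} gives $C^\flat\le B$.
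\end{proof}

\section{Pluricanonical sections on reducible schemes}

In this section we produce sections of log canonical divisors on snc schemes. Log canonical rings of such schemes need not be finitely generated \cite{Kol11}, so we will work on a normal variety of dimension one higher. The input is the following.

\begin{theorem}[{\cite[Theorem 11.1]{Ope26}, \cite[Theorem 1.1]{HJL26}}]
\label{TheoremFiniteGeneration}
Suppose that $(Z,\Delta)$ is an lc pair, projective over a quasi-projective variety, and that $K_Z+\Delta$ is relatively pseudo-effective. Then $(Z,\Delta)$ has a relative good minimal model. In particular, its relative log canonical ring is finitely generated.
\end{theorem}

The device in the next proof, making an snc divisor contractible, follows Kapovich and Koll\'ar \cite{KaK14}. Finite generation on a cone is used in a similar way in \cite{FG13}.

\begin{lemma}
\label{LemmaSections}
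Suppose that $\cA$ is smooth and projective over an affine variety. Let $\Gamma=\Gamma^+-\Gamma^-$ be a $\bQ$-divisor with snc support and coefficients at most $1$, written as the difference of its positive and negative parts. Let $T\le\Gamma^{=1}$ be a reduced divisor, and suppose that $K_\cA+\Gamma$ has nonnegative degree on every complete curve in $T$. Then for all sufficiently divisible $m$, there are finitely many sections $\sigma_j$ of $\O_T(m(K_\cA+\Gamma^+))$ such that
\[
\min_j u(\sigma_j)\le m\,u(\Gamma^-|_T)
\]
for every valuation $u$ of a component of $T$ that is centered on $T$.
\end{lemma}
\begin{proof}
We may assume that $\cA$ is connected. Choose a line bundle $L$ such that $L$ and $L(T)$ are very ample. Let $p$ be an equation of $T$ and let $q$ be a general section of $L(T)$. In the total space of $L^{-1}$, with tautological coordinate $z$, consider the hypersurface
\[
\cA^\circ=\{qz=p\},\qquad \pi:\cA^\circ\to\cA.
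\]
It is irreducible and regular in codimension one, hence normal, and $\pi$ is birational. The divisor $T^\circ=\Div z$ maps isomorphically onto $T$. We have $K_{\cA^\circ}=\pi^*K_\cA+\Div q$ and $\pi^*T=T^\circ+\Div q$. So the effective divisor $\Delta^\circ=T^\circ+\pi^*(\Gamma^+-T)$ satisfies
\[
K_{\cA^\circ}+\Delta^\circ=\pi^*(K_\cA+\Gamma^+)=\pi^*(K_\cA+\Gamma)+\pi^*\Gamma^-.
\]
In particular $(\cA^\circ,\Delta^\circ)$ is lc.

Contracting the zero section shows that $\cA^\circ$ is projective and birational over an affine variety, and that all of its complete curves lie in $T^\circ$. Hence $\pi^*(K_\cA+\Gamma)$ is relatively nef and big. Choose an effective $\bQ$-Cartier $\bQ$-divisor $E$ such that $\pi^*(K_\cA+\Gamma)-\epsilon E$ is ample for all small $\epsilon>0$.

Let $\bb_m$ be the base ideal of $|m(K_{\cA^\circ}+\Delta^\circ)|$. By Theorem \ref{TheoremFiniteGeneration}, we have $\bb_{km}=\bb_m^k$ for all $k$ once $m$ is sufficiently divisible. For each $\epsilon$ and each valuation $w$ centered on $\cA^\circ$, taking $k$ divisible enough gives
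\[
\frac{w(\bb_m)}{m}=\frac{w(\bb_{km})}{km}\le w(\pi^*\Gamma^-)+\epsilon\,w(E).
\]
Letting $\epsilon\to0$, we see that $\O(-m\pi^*\Gamma^-)$ is integral over $\bb_m$. Integral dependence persists on restriction to $T^\circ$, and the lemma follows.
\end{proof}

\section{Existence of log canonical boundaries}
\label{SectionBoundaries}

In this section we apply Lemma \ref{LemmaSections} to a model of $Y\times_XY$, and remove the $\bQ$-Cartier hypothesis for normal varieties.

\begin{theorem}
\label{TheoremLCType}
A normal affine variety $X$ is lc-pure if and only if there is an effective $\bQ$-divisor $\Delta_X$ such that $(X,\Delta_X)$ is log canonical.
\end{theorem}
\begin{proof}
One direction is trivial. For the other, we use Setting \ref{Setting} with $X_0=X$, and the objects of Proposition \ref{PropHodge}.

\emph{Step 1: a nef divisor.} The element $1\in V$ is a $G$-invariant rational section of $\O(1)$ on the bundle $\bP(\cV)$ of rank one quotients. Its divisor descends to a $\bQ$-Cartier $\bQ$-divisor on $\bP(\cV)/G$. Let $Q$ be a resolution of this quotient that does not change the generic fiber $\bP(V)$, and let $D$ be the pullback of that divisor to $Q$. Then $D$ is nef over $X$. The inclusion $V\subseteq S_K$ defines a morphism $Y_K\to\bP(V)\setminus\Supp D$.

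For a valuation $w$ of a component of $Y_K$ that is centered on $Y$, put $d(w)=-w(D)$. If $w$ is trivial on $K$, then $d(w)=0$. Otherwise, after extending $w$ to $Y_{K'}$ in any way, $d(w)$ is the minimum of $w$ on the stalk of $\cV$ at its center. In both cases, Proposition \ref{PropHodge} gives
\begin{equation}
\label{EquationD}
A_\omega(w)-A_s(w)\le d(w)\le w(\Lambda).
\end{equation}

\emph{Step 2: sections on the fiber square.} The scheme $P_K=Y_K\times_KY_K$ is demi-normal, and each of its nodes joins two distinct components. Indeed, it is $\mathrm{S}_2$, and at each codimension one point it is smooth over one of the factors. We use subscripts $1$ and $2$ for pullbacks from the factors. The form $\Theta=s_1s_2/\omega^b$ trivializes $b(K_{P_K}+\Delta_1+\Delta_2)$.

Embed $Y$ in some $\bA^r$, and let $P$ be the closure of $P_K$ in $\cB=\bA^r\times\bA^r\times Q\times Q$. Put $N=\frac12(D_1+D_2)$. Apply Lemma \ref{LemmaModel} to $P$, $\Theta$ and $N$, with the nodes of $P_K$ marked. Let $\Gamma$ be obtained from $\Gamma_0+\rho^*N$ by deleting the components that do not meet $T$. Then $(K_\cA+\Gamma)|_T\sim_\bQ\rho^*N|_T$ has nonnegative degree on complete curves.

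For a valuation $u$ centered on $T$, with restrictions $u_1$ and $u_2$ to the factors, write
\[
\bar d(u)=-u(N)=\tfrac12\big(d(u_1)+d(u_2)\big),\qquad \bar A(u)=\tfrac12\big(A_s(u_1)+A_s(u_2)\big)\ge0.
\]
By Lemma \ref{LemmaProduct} and \eqref{EquationD},
\begin{equation}
\label{EquationTwoBounds}
A_\Theta\ge2\bar A-A_\omega\qquad\text{and}\qquad\bar d\ge A_\omega-\bar A.
\end{equation}
If $u$ is a prime divisor on a component $T_i$ of $T$, its coefficient in $(\Gamma-T_i)|_{T_i}$ is $1-A_\Theta(u)-\bar d(u)$. This is at most $1$, by \eqref{EquationTwoBounds}. So all coefficients of $\Gamma$ are at most $1$, and Lemma \ref{LemmaSections} applies.

Take $m\ge2$ divisible by $b$, and write the resulting sections as $\sigma_j=g_j\Theta^{m/b}$. The $g_j$ are rational functions on $P_K$ that are regular at its nodes. The divisor of $\sigma_j$ is $\Div g_j+m(\rho^*N+\Gamma^-)|_T$. Since it is effective,
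\begin{equation}
\label{EquationLower}
u(g_j)\ge m\cdot\min\{\bar d(u),\,1-A_\Theta(u)\}\quad\text{for every prime divisor $u$ on a component of $T$.}
\end{equation}
The conclusion of Lemma \ref{LemmaSections} reads
\begin{equation}
\label{EquationUpper}
\min_ju(g_j)\le m\,\bar d(u)\quad\text{for every valuation $u$ centered on $T$.}
\end{equation}

\emph{Step 3: regularity in codimension one on $X$.} If $u$ is a prime divisor on the normalization of $P_K$, then $\bar d(u)=0$ and $A_\Theta(u)\le1$, so $u(g_j)\ge0$. Since $P_K$ is $\mathrm{S}_2$, it follows that $g_j\in S_K\otimes_KS_K$.

Now let $v$ be a prime divisor of $X$, with local ring $O$, uniformizer $t$ and residue field $\kappa$. Let $S_v$ be the image of $S\otimes_RO$ in $S_K$. We claim that
\begin{equation}
\label{EquationRegular}
g_j\in t^{m\ord_v\omega}\,(S_v\otimes_OS_v).
\end{equation}
For $c\in K^*$, replacing $\omega$, $\bar d(u)$ and $g_j$ by $\omega/c$, $\bar d(u)-u(c)$ and $g_j/c^m$ preserves \eqref{EquationTwoBounds} and \eqref{EquationLower}. So in proving the claim we may assume that $\omega$ is a generator at $v$. Let $F\subseteq S_v$ be the module of Lemma \ref{LemmaExtension} at the generic point of $v$. We will show that $g=g_j$ lies in $F\otimes_OF$.

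For a vertical divisor $w$ over $v$, let $x_w$ be a uniformizer. Put $\epsilon_w=1$ if $A_s(w)=0$, and $\epsilon_w=0$ otherwise, and let $F_w=x_w^{\epsilon_w}\O_{Y^\nu,w}$. By the definition of $F$, the map $F/tF\to\bigoplus_wF_w/tF_w$ is injective. Hence so is
\[
(F\otimes_OF)/t\longrightarrow\bigoplus_{w_1,w_2}(F_{w_1}/t)\otimes_\kappa(F_{w_2}/t).
\]
Each summand is filtered by copies of the reduced ring $\kappa(w_1)\otimes_\kappa\kappa(w_2)$, so it has no embedded primes. By considering the least $k\ge0$ with $t^kg\in F\otimes_OF$, we are reduced to proving that $g\in(F_{w_1}\otimes_OF_{w_2})_\xi$ for each generic point $\xi$ of $\Spec(\kappa(w_1)\otimes_\kappa\kappa(w_2))$.

Let $\O_\xi$ be the local ring of $Y^\nu\times_XY^\nu$ at $\xi$. It is a reduced one-dimensional complete intersection. Its dualizing module is generated by $\eta=\eta_1\eta_2/\omega$, where $\eta_i$ generates $\omega_{Y^\nu}$ at $w_i$. Let $u$ run over the branches of its normalization; these are prime divisors on components of $T$. By duality, the conductor of $\O_\xi$ consists of the functions $h$ for which $h\eta$ is regular on every branch. Therefore $A_\eta(u)\le1$, and a function $h$ lies in $\O_\xi$ as soon as $u(h)+A_\eta(u)>0$ for all $u$. Moreover,
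\[
A_\Theta(u)=A_\eta(u)-\sum_{i=1}^2\big(1-A_s(w_i)\big)u(x_{w_i})\le A_\eta(u)-\sum_{i=1}^2\epsilon_{w_i}u(x_{w_i}).
\]
Thus $A_\Theta(u)\le1$, and it is enough to show that $u(g)+A_\Theta(u)>0$.

We have $A_\omega(u)=u(t)$. Since $A_s(w_i)\le1\le w_i(t)$, we also have $\bar A(u)\le u(t)$. So \eqref{EquationTwoBounds} gives $\bar d(u)\ge0$ and $A_\Theta(u)+2\bar d(u)\ge u(t)>0$. As $m\ge2$, both
\[
m\,\bar d(u)+A_\Theta(u)\qquad\text{and}\qquad m\big(1-A_\Theta(u)\big)+A_\Theta(u)
\]
are positive. Together with \eqref{EquationLower}, this proves \eqref{EquationRegular}.

\emph{Step 4: descent.} For $n\ge1$, put $\ba_n=H^0(X,\O_X(-nm\Div\omega))\subseteq K$. Cover $X'$ by finitely many affine open sets $\Spec R'$ on which $\Lambda=\Div\varphi$. For one such set, let $\tld S\subseteq S_K\otimes_KS_K\otimes_KK'$ be the ring generated by $R'$, the two copies of $S$, and the elements $g_j/\varphi^m$.

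These last elements generate the unit ideal of $\tld S$. If not, they lie in a maximal ideal, and we can choose a valuation $u$ of a component of $\Spec\tld S$ centered there. It is nonnegative on both copies of $S$, so it has a center on $T$. Then \eqref{EquationUpper} and \eqref{EquationD} give $\min_ju(g_j)\le m\,u(\varphi)$, a contradiction. We thus obtain a finite relation
\[
1=\sum_kz_k\,r_k\,\varphi^{-n_km},\qquad n_k\ge1,\quad r_k\in R',
\]
where $z_k$ is the product of an element of $S\otimes_RS$ with $n_k$ of the functions $g_j$.

By \eqref{EquationRegular}, we have $z_k\in t^{n_km\ord_v\omega}(S_v\otimes S_v)$ for each prime divisor $v$ of $X$. A single expression for $z_k$ exhibits this for all but finitely many $v$. So these memberships continue to hold with $S$ replaced by a suitable finitely generated submodule $S_0$ containing $1$. Let $\lambda$ be a splitting on $S_0$. Then $(\lambda\otimes\lambda)(z_k)\in\ba_{n_k}$. Applying $\lambda\otimes\lambda\otimes\mathrm{id}_{K'}$ to the relation gives
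\[
1\in\sum_k\ba_{n_k}\varphi^{-n_km}R'.
\]
Hence each valuation $v$ centered on $\Spec R'$ satisfies $v(\ba_{n_k})\le n_km\,v(\Lambda)$ for some $k$.

Let $n$ be a common multiple of the $n_k$ from all of the open sets. Using $\ba_{n_k}^{n/n_k}\subseteq\ba_n$ and \eqref{EquationLambda}, we conclude that
\begin{equation}
\label{EquationFinal}
v(\ba_n)\le nm\,A_\omega(v)\quad\text{for every valuation $v$ centered on $X$.}
\end{equation}
Let $a$ be a general $\bC$-linear combination of generators of $\ba_n$, and put
\[
\Delta_X=\tfrac1{nm}\Div a-\Div\omega.
\]
Then $\Delta_X\ge0$ and $K_X+\Delta_X\sim_\bQ0$. On a log resolution with $\ba_n\O=\O(-E)$, the crepant boundary is the sum of $\frac1{nm}E-\Div\omega$ and $\frac1{nm}$ times a general member of a free linear system. Its coefficients are at most $1$ by \eqref{EquationFinal}. So $(X,\Delta_X)$ is lc.
\end{proof}

\begin{corollary}
\label{CorollaryZhuang}
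Suppose that $Y\to X$ is a pure morphism of affine varieties. If $Y$ is of lc type, then so is $X$. In particular, the quotient of an affine variety of lc type by a reductive group is of lc type.
\end{corollary}
\begin{proof}
A pure subring of a normal domain is normal, so Lemma \ref{LemmaBasic} and Theorem \ref{TheoremLCType} apply. A ring of invariants of a reductive group is a direct summand.
\end{proof}

\begin{corollary}
Suppose that $W$ is an affine union of lc centers of an lc pair, and that $W\to Z$ is a pure morphism to an affine scheme. Then $Z$ is lc-pure. It is slc if it is demi-normal and $\bQ$-Gorenstein, and it is of lc type if it is normal.
\end{corollary}
\begin{proof}
Combine Theorem \ref{TheoremUnion} and Lemma \ref{LemmaBasic} with Corollary \ref{CorollaryQGorenstein} and Theorem \ref{TheoremLCType}.
\end{proof}

\section{Further Questions}
\label{SectionQuestions}

Our results leave the following problems open.

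\begin{question}
Does every demi-normal lc-pure scheme locally underlie an slc pair? The sections built in Section \ref{SectionBoundaries} would have to be made compatible along the conductor. We do not know how to do this, even for unions of lc centers.
\end{question}

\begin{question}
Is lc-purity equivalent to having dense $F$-pure type? By Corollary \ref{CorollaryQGorenstein}, for normal $\bQ$-Gorenstein varieties this is the usual conjecture relating log canonical and $F$-pure singularities.
\end{question}

\end{document}
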